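\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{conjecture}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\bZ}{\mathbb Z}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bA}{\mathbb A}
\newcommand{\bD}{\mathbb D}
\newcommand{\bH}{\mathbb H}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\barQ}{\overline{\mathbb Q}_\ell}
\newcommand{\La}{\Lambda}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\hL}{\widehat{\mathcal L}}
\newcommand{\cS}{\mathcal S}
\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cE}{\mathcal E}
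\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cO}{\mathcal O}
\newcommand{\fM}{\mathfrak M}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}
\newcommand{\pH}{{}^pH}
\newcommand{\pD}{{}^pD}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\Perv}{Perv}
\DeclareMathOperator{\Spr}{Spr}
\DeclareMathOperator{\sgn}{sign}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Nm}{Nm}

\begin{document}

\title{On the conjectures of Braverman--Kazhdan:\\ modular coefficients and exactness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the coefficient fields for which Chen's vanishing conjecture, a generalization of the acyclicity conjecture of Braverman and Kazhdan, is true. It holds for all connected reductive groups, in every characteristic of the ground field, when the characteristic of the coefficients is not $2$ or $3$. It fails in those two characteristics. We give modified statements that cover the small primes and integral coefficients. We also prove the exactness conjecture of Braverman and Kazhdan for $\ell$-adic sheaves. Both results rest on a t-exact and conservative Mellin transform for actions of reductive groups.
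\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The main theorem of \cite{C2} is an acyclicity statement for certain $\barQ$-sheaves on a reductive group. We extend it to modular and integral coefficients, and we show that it controls the perverse amplitude of convolution with these sheaves. We first recall the two conjectures involved and what is known about them.

\subsection{The vanishing conjecture}
Let $k$ be an algebraically closed field of characteristic $p\geq0$ and let $\ell\neq p$ be a prime. Let $E$ be a finite extension of $\bQ_\ell$, with ring of integers $\cO$ and residue field $\kappa$. Our sheaves have coefficients in $\La\in\{\kappa,\cO,E\}$. We enlarge $E$ whenever convenient, so the results also hold over $\barQ$ and $\overline{\mathbb F}_\ell$.

Let $G$ be a connected reductive group over $k$, with Borel subgroup $B=TU$ and Weyl group $W$. By a \emph{tame character} we mean a continuous character $\xi$ of the tame fundamental group of $T$ with values in a finite extension of $\La$ (of $\kappa$, if $\La=\cO$). It defines a local system $\cL_\xi$. The following notion is due to Chen \cite{C1}.

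\begin{definition}\label{central}
A $W$-equivariant perverse sheaf $\cF$ on $T$ is \emph{central} (resp. \emph{$*$-central}) if the reflection $s_\alpha$ acts by $-1$ on $H^*_c(T,\cF\otimes^L\cL_\xi)$ (resp. $H^*(T,\cF\otimes^L\cL_\xi)$) for every tame character $\xi$ and every root $\alpha$ such that $\check\alpha^*\cL_\xi$ is trivial.
\end{definition}

We call a conjugation equivariant complex $\Phi$ on $G$ \emph{vanishing} (resp. \emph{$*$-vanishing}) if
\[
H_c^*(xU,i^*\Phi)=0\qquad(\text{resp. } H^*(xU,i^!\Phi)=0)\qquad\text{for all }x\in G\setminus B,
\]
where $i$ is the inclusion of $xU$. If $\Phi$ is $*$-vanishing, its direct image to $G/U$ is a complex on $T=B/U$, which we denote by $\Res\Phi$.

The parabolic induction $\Ind(\cF)$ of a $W$-equivariant perverse sheaf is a perverse sheaf with an action of $W$. We form its invariants $\Ind(\cF)^W$ and coinvariants $\Ind(\cF)_W$ in the abelian category of perverse sheaves. They agree when $|W|$ is invertible in $\La$. The following statement was proposed in \cite{C1} for $\barQ$-coefficients.

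\begin{conjecture}\label{vanishing conj}
Let $\La$ be a field. If $\cF$ is central, then $\Ind(\cF)^W$ is vanishing. Equivalently, by Verdier duality, if $\cF$ is $*$-central, then $\Ind(\cF)_W$ is $*$-vanishing.
\end{conjecture}

In characteristic zero this is now a theorem. Chen \cite{C2} proved it for strongly central sheaves and for all but finitely many $p$. Bezrukavnikov, Ionov, Tolmachov and Varshavsky \cite{BITV} removed the restriction on $p$. Bezrukavnikov and Deshpande \cite{BD} showed that the categories of central and of vanishing perverse $\barQ$-sheaves are equivalent. Gannon and Ginzburg \cite{GG} gave another proof for $D$-modules.

The framework of \cite{BITV} includes modular sheaves on complex groups, under the assumption that $\ell$ does not divide $|W|$. When $\ell$ divides $|W|$, taking invariants is not exact, and $\Ind(\cF)^W$ need not be a direct summand of $\Ind(\cF)$. I know of no earlier result on Conjecture \ref{vanishing conj} in that case.

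\subsection{Braverman--Kazhdan conjectures}\label{BK}
Assume $p>0$ and fix a non-trivial additive character $\psi$. Let $\rho$ be a representation of the dual group, with weights $\lambda_1,\dots,\lambda_n$. Let $\mathrm{pr}=\prod\lambda_i:\Gm^n\to T$, and let $\mathrm{tr}:\Gm^n\to\bA^1$ be the sum of the coordinates. The $\rho$-Bessel sheaves on $T$ are
\[
\Phi_{T,\rho}=\mathrm{pr}_!\,\mathrm{tr}^*\cL_\psi[n],\qquad
\Phi^*_{T,\rho}=\mathrm{pr}_*\,\mathrm{tr}^*\cL_\psi[n].
\]
They have $W$-equivariant structures, built from permutations of the coordinates and signs \cite{BK2,CN}. Over $E$ they are central and $*$-central respectively \cite[Theorem 1.4]{C1}. The $\rho$-Bessel sheaves on $G$ are the perverse $E$-sheaves $\Phi_{G,\rho}=\Ind(\Phi_{T,\rho})^W$ and $\Phi^*_{G,\rho}=\Ind(\Phi^*_{T,\rho})^W$. So the acyclicity conjecture of \cite{BK1} is a case of Conjecture \ref{vanishing conj}.

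Braverman and Kazhdan made a second conjecture, modelled on the t-exactness of the Fourier--Deligne transform. They stated it under a positivity assumption on $\rho$.

\begin{conjecture}[{\cite[Conjecture 1.8]{BK2}}]\label{exactness conj}
Convolution with $\Phi_{G,\rho}$ takes perverse sheaves on $G$ to perverse sheaves.
\end{conjecture}

The analogue for $D$-modules was proved by Chen \cite{C0} for admissible $D$-modules, and by Gannon and Ginzburg \cite{GG} for all $D$-modules. The proof in \cite{GG} writes the convolution as a tensor product over the center of the enveloping algebra, a formula with no $\ell$-adic analogue. The $\ell$-adic case is left open there.

\subsection{The main results}
None of the theorems below requires an assumption on $p$ or on the center of $G$.

\begin{thm}\label{main}
Let $\La$ be a field.
\begin{enumerate}
\item If the characteristic of $\La$ is not $2$ or $3$, then Conjecture \ref{vanishing conj} holds for every $G$.
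\item The conjecture fails for $\mathrm{SL}_2$ if $\La$ has characteristic $2$. It fails for $\mathrm{GL}_3$ if $\La$ has characteristic $3$ and $p\neq2$.
\end{enumerate}
\end{thm}

The two primes fail for different reasons. At $\ell=3$, Definition \ref{central} is too weak. We replace it by the requirement that the Mellin transform of $\cF\otimes\sgn$ carry an action of the Demazure operators, and we then say that $\cF$ \emph{satisfies descent} (Definition \ref{descent}). If $6$ is invertible in $\La$, every $*$-central sheaf satisfies descent.

At $\ell=2$ the coinvariants are too large, and we use instead the image of $\Nm=\sum_{w\in W}w$. Call $\cF$ \emph{flat} if $H^i(T,\cF\otimes^L\cL_\xi)=0$ for all $i\neq0$ and all $\xi$.

\begin{thm}\label{integral}
Let $\La\in\{\kappa,\cO,E\}$, and let $\cF$ be a $W$-equivariant perverse sheaf on $T$ that satisfies descent.
\begin{enumerate}
\item If $2$ is invertible in $\La$, then $\Phi=\Ind(\cF)_W$ is $*$-vanishing and $\Res\Phi\simeq\cF$.
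\item If $\cF$ is flat, then for every $\ell$ the image $\Phi=\Nm\Ind(\cF)$ is $*$-vanishing and $\Res\Phi\simeq\cF$.
\end{enumerate}
\end{thm}

If $G$ acts on a variety $Y$ by $a:G\times Y\to Y$, we write $\Phi*M=a_*(\Phi\boxtimes M)$ and $\Phi*_!M=a_!(\Phi\boxtimes M)$.

\begin{thm}\label{amplitude}
Let $\La\in\{\kappa,\cO,E\}$ and let $\Phi$ be a $*$-vanishing complex. Suppose that
\[
H^i(T,\Res\Phi\otimes^L\cL_\xi)=0\qquad\text{for all $\xi$ and all }i\notin[m,m'].
\]
Then for every $G$-variety $Y$ and every perverse sheaf $M$ on $Y$, the complex $\Phi*M$ lies in perverse degrees $[m,m']$.
\end{thm}

The bound is optimal. If $\La$ is a field, $Y=G/U$ and $M$ is the shifted local system $\cL_\xi$ on $B/U$, then $\Phi*M\simeq R\Gamma(T,\Res\Phi\otimes\cL_\xi^{-1})\otimes M$.

\subsection{Applications}

\begin{corollary}\label{Bessel}
Let $\rho$ be any representation of the dual group.
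\begin{enumerate}
\item Conjecture \ref{exactness conj} holds. More generally, $\Phi_{G,\rho}*_!(-)$ and $\Phi^*_{G,\rho}*(-)$ are t-exact on every $G$-variety.
\item For every $\ell\neq p$, each of the two sheaves has a torsion-free perverse $\cO$-form. This form and its reduction to $\kappa$ are vanishing (resp. $*$-vanishing) and have the exactness property in (1).
\end{enumerate}
\end{corollary}

\begin{remark}
We work with \'etale sheaves only, and $\cF$ is always perverse. For $\La=E$ the case of complexes follows by \cite[Lemma 7.2]{C2}, so Theorem \ref{main} contains the $\ell$-adic part of the main theorem of \cite{C2}. We give no construction for non-flat $\cF$ when $2$ is not invertible.
\end{remark}

\subsection{Outline of the proof}
There are three steps.

Step 1. Gabber and Loeser \cite{GL} proved that the Mellin transform on a torus is t-exact. We prove the same for a functor $J_\chi$ attached to $G$ (Theorem \ref{J}). It is the composite of the Harish-Chandra transform, the Mellin transform along $T$, and the long intertwining functor. Its values are sheaves over a power series ring $R$. We prove exactness one prime of $R$ at a time. At the closed point we use that $G/T$ is affine, and at the other primes we pass to a Levi subgroup. Theorem \ref{amplitude} follows quickly.

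Step 2. We show that $J_\chi\Ind(\cF)$, with its $W$-action, is governed by the Mellin transform of $\cF$. By Step 1, $J_\chi$ commutes with coinvariants and with images.

Step 3. If $\cF$ satisfies descent, its Mellin transform is built from those of skyscraper sheaves at central points. This reduces Theorem \ref{integral} to a property of the Springer sheaf.

\begin{remark}
The idea of testing acyclicity against monodromic sheaves is Chen's \cite{C2}. The isomorphism between the invariants of the Springer sheaf and the skyscraper at $e$ is also a basic input of \cite{BITV}. On character sheaves, the t-exactness of the Harish-Chandra transform followed by the long intertwining functor is proved in \cite{BFO,CY}; see also \cite{GIT}. Bezrukavnikov and Yom Din \cite{BY} conjectured it for all equivariant sheaves on $G$, and suggested that there should be a Mellin transform for reductive groups. Theorem \ref{J} is a completed variant of their conjecture. We do not prove the conjecture itself.
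\end{remark}

\subsection{Organization}
Section 2 fixes notation. Section 3 treats induction and the Springer sheaf. Section 4 treats the Mellin transform on $T$ and descent. Section 5 constructs $J_\chi$. Section 6 proves Theorem \ref{integral}, Section 7 proves Theorem \ref{main}, and Section 8 proves Theorem \ref{amplitude} and Corollary \ref{Bessel}.

\section{Notations}

\subsection{}
We put $r=\dim T$ and $d=\dim U$, and write $B^-=TU^-$ for the opposite Borel subgroup. We write $X$ for the cocharacter lattice of $T$ and $\pi$ for the tame fundamental group of $T$. We fix a homomorphism $\exp:\bQ/\bZ\to k^\times$ that is injective on the prime-to-$p$ part. It identifies $X$ with a dense subgroup of $\pi$. Tate twists are omitted.

\subsection{}
A \emph{coefficient ring} is a complete regular local ring $(A,\fm)$ with finite residue field of characteristic $\ell$. We write $D(Y,A)$ for the bounded derived category of constructible $\fm$-adic complexes on $Y$; see \cite{Ek}, \cite[Appendix A]{GL} and \cite[Section 2]{Et}. We use the following standard facts. The six operations are $A$-linear, commute with derived tensor product by finite $A$-modules, and satisfy base change and the K\"unneth formula. The heart $\Perv(Y,A)$ of the middle perverse t-structure is noetherian and satisfies Nakayama's lemma. Its objects killed by $\fm$ form $\Perv(Y,A/\fm)$.

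Categories and rings for $\La=E$ are obtained from those for $\cO$ by inverting $\ell$. On a quotient stack $Y/H$ we use the t-structure for which the forgetful functor to $D(Y,A)$ is t-exact. If $\fp\subset A$ is a prime ideal, a statement about complexes holds \emph{at $\fp$} if it holds modulo perverse sheaves killed by an element of $A\setminus\fp$.

\begin{lemma}\label{algebra}
\begin{enumerate}
\item Let $A\to A'$ be a local homomorphism of coefficient rings, and let $\Xi:D(Y,A)\to D(Y',A')$ be an $A$-linear triangulated functor. If $\pH^i\Xi(P)=0$ for all perverse $P$ killed by $\fm$, then this holds for all perverse $P$.
\item The functor $P\mapsto(P/\fm^nP)_n$ from perverse sheaves to pro-objects is exact and conservative.
\item Let $M\in\pD^{\geq c}$, and suppose that $\pH^cM$ is non-zero and killed by a power of $\fm$. Then $\pH^{c-\dim A}(M\otimes^L_AA/\fm)\neq0$.
\end{enumerate}
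\end{lemma}

\begin{proof}
(1) Take a counterexample $P$ with maximal annihilator, and take $x\in\fm$ not killing $P$. The $x$-power torsion $P_0\subset P$ is a finite extension of objects with larger annihilator, so $\pH^i\Xi(P_0)=0$. On $P_1=P/P_0$ the element $x$ is injective, and $\pH^i\Xi(P_1/xP_1)=0$. So $x$ is surjective on $\pH^i\Xi(P_1)$, which is therefore zero. This is a contradiction.

(2) Conservativity is Nakayama's lemma. Exactness is the Artin--Rees lemma, whose proof we recall. Given $P'\subset P$ and $n$, choose $Q\subset P$ maximal with $Q\cap P'=\fm^nP'$. Then $P/Q$ is an essential extension of $P'/\fm^nP'$. For $x\in\fm$ and $j$ large, the kernel and image of $x^j$ on $P/Q$ meet trivially, so $x^j=0$ on $P/Q$. Hence $\fm^{n'}P\cap P'\subset\fm^nP'$ for $n'$ large.

(3) By the Koszul resolution, this perverse sheaf is the largest subobject of $\pH^cM$ killed by $\fm$.
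\end{proof}

By (1), Artin's theorem \cite[4.1]{BBD} holds over $A$: for an affine morphism $f$, the functor $f_*$ is right t-exact and $f_!$ is left t-exact.

\subsection{}
For a connected unipotent group $V$ of dimension $v$ acting on $Y$, we put
\[
\Av_*^VM=\La_V[v]*M,\qquad \Av_!^VM=\La_V[v]*_!M.
\]
The first functor is right t-exact and the second is left t-exact. The shifts $\Av_*^V[-v]$ and $\Av_!^V[v]$ are the right and left adjoints to the inclusion of the $V$-equivariant complexes.

For a complex $\cF$ on $T$, let $\cF_B$ be its pull-back to $B$, shifted by $[d]$ and extended by zero to $G$. A conjugation equivariant complex $\Phi$ is $*$-vanishing with $\Res\Phi\simeq\cF$ if and only if $\Av_*^U\Phi\simeq\cF_B$, where $U$ acts by left translation.

\section{Induction and the Springer sheaf}

\subsection{The induction functor}
Let $\widetilde G=\{(g,xB):x^{-1}gx\in B\}$, with its maps $\tilde c:\widetilde G\to G$ and $\tilde q:\widetilde G\to T$. By definition $\Ind(\cF)=\tilde c_*\tilde q^*\cF[2d]$. Put
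\[
\cS=(\tilde c,\tilde q)_*\La[\dim G]\in D(G\times T,\La).
\]
Since $\tilde c$ is small, $\cS$ is the intermediate extension of its restriction to $G^{\rm rs}\times T$. Hence it is equivariant for the action of $W$ on the second factor.

Let $\delta:G\times T\to G\times T\times T$ be the diagonal. For a complex $\cK$ on $G\times T$ put
\[
\langle\cK,\cF\rangle=\mathrm{pr}_{G*}\,\delta^!(\cK\boxtimes\cF)[r].
\]
As $\tilde q$ is smooth and $\tilde c$ is proper, the natural map $\delta^*(\cS\boxtimes\cF)[-r]\to\delta^!(\cS\boxtimes\cF)[r]$ is an isomorphism, and $\Ind(\cF)=\langle\cS,\cF\rangle$. This formula gives the usual action of $W$ on $\Ind(\cF)$ when $\cF$ is $W$-equivariant. It shows that the action is compatible with Verdier duality.

It also shows that $\Ind$ is t-exact. Indeed, the diagonal is cut out by $r$ equations, so $\delta^*[-r]$ is left t-exact and $\delta^![r]$ is right t-exact, and $\mathrm{pr}_G$ is finite on the support of $\cS$.

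Let $\cS^0$ be the constant sheaf on the graph of $B\to T$, shifted by $[d+r]$. The Gysin map for the fiber $B\subset\widetilde G$ over $eB$ is a map $\cS^0[-d]\to\cS$. By adjunction it gives
\begin{equation}\label{u}
u:\cS^0\to\Av_*^U\cS,\qquad\text{and hence}\qquad u_\cF=\langle u,\cF\rangle:\cF_B\to\Av_*^U\Ind(\cF).
\end{equation}

\subsection{The Springer sheaf}
Write $\delta_x$ for the skyscraper sheaf at a point $x$, and put $\Spr=\Ind(\delta_1\otimes\sgn)$. Its stalk at a unipotent element $x$ is $R\Gamma(\cB_x)[2d]\otimes\sgn$, where $\cB_x\subset G/B$ is the Springer fiber. Since $W$ acts on $H^{2d}(G/B)$ by the sign character, the trace $H^{2d}(G/B)\to\La$ defines a $W$-invariant surjection
\[
\epsilon:\Spr\to\delta_e.
\]
The class of a point has trace $1$. So $\Av_*^U(\epsilon)\circ u_{\delta_1}$ is the identity of $\La_U[d]$.

\begin{lemma}\label{Springer}
\begin{enumerate}
\item If $2$ is invertible in $\La$, then $\epsilon$ induces an isomorphism $\Spr_W\simeq\delta_e$.
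\item For every $\La$, the maps $\epsilon$ and $\Nm$ have the same kernel on $\Spr$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) It suffices to show that $\Spr_W$ is supported at $e$, since it is then determined by $H^0$ of its stalk. Suppose that its support has a component of dimension $m>0$, and let $x$ be a general point of that component. The functor $H^{-m}(-)_x$ is right exact on the perverse sheaves involved. Hence $(H^{2d-m}(\cB_x)\otimes\sgn)_W\neq0$.

By semismallness, $H^{2d-m}(\cB_x)$ has a basis $\{c_Y\}$ indexed by the components $Y$ of $\cB_x$ of dimension $d-m/2$. Fix $Y$. As $Y\neq G/B$, there is a simple root $\alpha$ such that $Y$ is not a union of fibers of $G/B\to G/P_\alpha$. Since $Y$ is a component, the fiber through a general point of $Y$ is not contained in $\cB_x$. That fiber then contains only one fixed point of the unipotent element $x$. So $\cB_x\to(G/P_\alpha)^x$ is bijective over an open subset whose preimage is a dense open subset of $Y$. It follows that $c_Y$ is pulled back from $(G/P_\alpha)^x$.

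Such classes are fixed by $s_\alpha$. Indeed, let $\tilde c_\alpha$ be the analogue of $\tilde c$ for $P_\alpha$. The map $\tilde c_{\alpha*}\La\to\tilde c_*\La$ is $s_\alpha$-invariant over $G^{\rm rs}$, hence everywhere by smallness. So $2c_Y=0$ in $(H^{2d-m}(\cB_x)\otimes\sgn)_W$ for every $Y$. This is a contradiction.

(2) The module $\Hom(\delta_e,\Spr)$ is free of rank one, generated by the map $\eta$ dual to $\epsilon$. This map is non-zero over $\kappa$, so it is injective for every $\La$. The composite $\epsilon\eta$ is the self-intersection number of $G/B$ in $G\times^BU$, which is $\pm|W|$. Over $E$, part (1) gives $\Nm=c\,\eta\epsilon$ for a scalar $c$, and $\epsilon\Nm=|W|\epsilon$ forces $c=\pm1$. The identity $\Nm=\pm\eta\epsilon$ then holds over $\cO$, where $\Spr$ is torsion-free, and over $\kappa$ by reduction.
\end{proof}

\section{Mellin transform and descent for $*$-central sheaves}

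\subsection{Mellin transform for torus actions}
Let $R=\La[[\pi_\ell]]$ be the completed group algebra of the pro-$\ell$ quotient of $\pi$. For $\La=\kappa$ or $\cO$ it is a power series ring in $r$ variables, and $\fm$ now denotes its maximal ideal. From here on, $\chi$ denotes a character of $\pi$ of finite order prime to $\ell$. Let $\hL_\chi$ be the rank one $R$-local system on $T$ with monodromy $\gamma\mapsto\chi(\gamma)[\gamma]$. For a complex $M$ on a $T$-variety $Y$, and a complex $\cF$ on $T$, put
\[
\Pi_\chi M=\hL_\chi[r]*M\in D(Y,R),\qquad \fM_\chi(\cF)=R\Gamma(T,\cF\otimes\hL_\chi^{-1}).
\]
Then $\Pi_\chi\cF=\hL_\chi[r]\otimes_R\fM_\chi(\cF)$. As $\chi$ varies, the derived fibers of $\fM_\chi(\cF)$ at closed points of $\Spec R$ are the complexes $R\Gamma(T,\cF\otimes^L\cL_\xi^{-1})$.

The next proposition is a relative form of results of Gabber, Loeser and Laumon \cite[Section 3.4]{GL}. We include a proof because we need other coefficients.

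\begin{prop}\label{torus}
\begin{enumerate}
\item The functor $\Pi_\chi$ is t-exact. This remains true with any coefficient ring in place of $\La$.
\item If $\Pi_\chi M=0$ for all $\chi$, then $M=0$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Writing $T$ as a product, we may assume $T=\Gm$. By Lemma \ref{algebra}(1) we may assume that the coefficients form a finite field.

Let $P$ be a perverse sheaf on $\Gm$. The sheaf $H^{-1}P$ has no sections with finite support. An open subgroup of the Galois group of $k(\Gm)$ acts trivially on its generic stalk, and acts on $\hL_\chi$ by a non-trivial character with values in the domain $R$. Hence $H^0(\Gm,\hL_\chi\otimes H^{-1}P)=0$. So $R\Gamma(\Gm,\hL_\chi\otimes-)$ is left t-exact.

Now let $M$ be perverse on $Y$. Then $\Pi_\chi M=\mathrm{pr}_{Y*}(\hL_\chi\otimes M')$, where $M'$ is the perverse pull-back of $M$ along $(t,y)\mapsto t^{-1}y$. It lies in $\pD^{\leq0}$ by Artin's theorem. If $y$ is a general point of an irreducible subvariety of dimension $s$, the $!$-restriction of $M'$ to $\Gm\times y$ lies in $\pD^{\geq s}$. By base change and the previous paragraph, $i_y^!\Pi_\chi M$ lies in degrees $\geq s$. Thus $\Pi_\chi M\in\pD^{\geq0}$.

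(2) First let $\La=\kappa$. Reducing modulo $\fm$ gives $\cL_\chi*M=0$ for all $\chi$. To deduce $M=0$ from this we may assume $T=\Gm$. By $!$-restriction along orbit maps we may assume $Y=\Gm$. By Nakayama's lemma and (1), every simple constituent $P$ of the perverse cohomology of $M$ satisfies $R\Gamma(\Gm,P\otimes\cL_\chi^{-1})=0$ for all $\chi$. By the Grothendieck--Ogg--Shafarevich formula, $P$ is lisse and tame. After enlarging $\kappa$ it is some $\cL_\chi[1]$, which is absurd.

If $P\neq0$ is perverse over $\cO$, it has a non-zero quotient defined over $\kappa$, so $\Pi_\chi P\neq0$ for some $\chi$. If $P$ is torsion-free, then so is $\Pi_\chi P$, by exactness. This settles $\cO$ and $E$.
\end{proof}

\subsection{Demazure operators}
Write $e^\lambda\in\bZ[X]$ for $\lambda\in X$, and put $t_\alpha=e^{\check\alpha}$. Let $\bH\subset\End(\bZ[X])$ be the ring generated by $\bZ[X]$ and the Demazure operators
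\[
D_\alpha=(1-t_\alpha^{-1})^{-1}(1-t_\alpha^{-1}s_\alpha),\qquad\alpha\text{ simple}.
\]
It contains $\bZ[X]\rtimes W$. Let $X'\subset X\otimes\bQ$ be the lattice generated by $X$ and the fundamental coweights, and let $\bH'$ be the corresponding ring for $X'$. The group $X'/X$ is finite and $W$ acts trivially on it. We use three classical facts.
\begin{itemize}
\item[(a)] The ring $\bH$ is free over $\bZ[X]$ on the products $D_w$, $w\in W$. Its defining relations are the commutation rule between $D_\alpha$ and $\bZ[X]$, the relation $D_\alpha^2=D_\alpha$, and the braid relations \cite{De,HLS}. Each of them involves at most two simple roots.
\item[(b)] The ring $\bZ[X']$ is finite and free over $\bZ[X']^W$, and $\bH'=\End_{\bZ[X']^W}(\bZ[X'])$ \cite{St2,HLS}.
\item[(c)] Let $W_I$ be a standard parabolic subgroup of $W$. The stabilizer in $W_I$ of a geometric point $x$ of $\Spec\bZ[X']$ is generated by the reflections $s_\alpha\in W_I$ with $t_\alpha(x)=1$ \cite{St1}.
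\end{itemize}

Let $\theta=W\chi$ be an orbit. Put $R_\theta=\prod_{\chi'\in\theta}R$, which is the completion of $\La[X]$ along $\theta$ when $\La\neq E$. Put $\hL_\theta=\bigoplus_{\chi'\in\theta}\hL_{\chi'}$ and $\fM_\theta=\bigoplus_{\chi'\in\theta}\fM_{\chi'}$. If $\cF$ is a $W$-equivariant perverse sheaf, then $\fM_\theta(\cF)$ is a finite $R_\theta\rtimes W$-module. With $S_\theta=R_\theta^W$ we have $R_\theta=\bZ[X]\otimes_{\bZ[X]^W}S_\theta$. We also put
\[
R'_\theta=\bZ[X']\otimes_{\bZ[X]^W}S_\theta,\qquad S'_\theta=\bZ[X']^W\otimes_{\bZ[X]^W}S_\theta .
\]

\begin{definition}\label{descent}
A $W$-equivariant perverse sheaf $\cF$ \emph{satisfies descent} if, for every $\theta$, the action of $R_\theta\rtimes W$ on $\fM_\theta(\cF\otimes\sgn)$ extends to an action of $\bH\otimes_{\bZ[X]^W}S_\theta$.
\end{definition}

\begin{lemma}\label{presentation}
\begin{enumerate}
\item If $\cF$ satisfies descent, then $\fM_\theta(\cF\otimes\sgn)$ is a direct summand of an $R_\theta\rtimes W$-module of the form $R'_\theta\otimes_{S'_\theta}N$, with $N$ finite over $S'_\theta$. If $\cF$ is flat, then $N$ can be taken projective.
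\item The $R_\theta\rtimes W$-module $R'_\theta$ is a finite direct sum of modules $\fM_\theta(\delta_z)$ with $z$ in the center of $G$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $M=\fM_\theta(\cF\otimes\sgn)$ and $M'=\bZ[X']\otimes_{\bZ[X]}M$. The module $M'$ is graded by $X'/X$, the action of $W$ preserves the grading, and $M$ is the part of degree zero. By (a) we have $M'=\bH'\otimes_\bH M$. By (b) this is a module over $\End_{S'_\theta}(R'_\theta)$, so $M'=R'_\theta\otimes_{S'_\theta}N$ by Morita equivalence. If $\cF$ is flat, then $M$ is projective over $R_\theta$. Hence $M'$, and therefore $N$, is projective over $S'_\theta$.

(2) We have $R'_\theta=\bigoplus_{\mu\in X'/X}R_\theta e^\mu$. The point $z=\exp(\mu)\in T$ is central, since the roots are integral on $\mu$. The points $\exp(\mu/n)$, for $n$ prime to $p$, define a lift of $z$ to the universal tame cover of $T$. An element $w\in W$ moves this lift by $w\mu-\mu\in X\subset\pi$. So $R_\theta e^\mu$ is the stalk of $\hL_\theta^{-1}$ at $z$ or at $z^{-1}$, according to the sign convention for monodromy.
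\end{proof}

The next proposition reduces descent to reflections. In characteristic zero a reduction of this kind is due to Lonergan \cite{Lo}.

\begin{prop}\label{central implies descent}
A $W$-equivariant perverse sheaf $\cF$ satisfies descent in each of the following cases:
\begin{enumerate}
\item $6$ is invertible in $\La$ and $\cF$ is $*$-central;
\item $\La=\cO$, the sheaf $\cF$ is flat, and $\cF\otimes E$ is $*$-central.
\end{enumerate}
\end{prop}

\begin{proof}
Define $M$ and $M'$ as in the previous proof.

(1) Let $I$ be a set of one or two simple roots. Then $|W_I|\in\{2,4,6,8,12\}$ is invertible. By (c) and Definition \ref{central}, the stabilizer in $W_I$ of any closed geometric point $x$ of $\Spec R'_\theta$ acts trivially on $\Tor_*(M',k(x))$. It follows that
\[
R'_\theta\otimes_{(R'_\theta)^{W_I}}(M')^{W_I}\longrightarrow M'
\]
is an isomorphism. This is the criterion of \cite{Ne}, whose proof runs as follows. The condition on $\Tor_0$, averaging, and Nakayama's lemma show that $M'$ is generated by its invariants. The kernel has no invariants, and by the condition on $\Tor_1$ it is also generated by its invariants.

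For $\alpha\in I$ we can therefore let $D_\alpha$ act on $M'$ as $D_\alpha\otimes1$. These operators preserve $M$ and satisfy the relations of $\bH$ that involve only $I$. Since $(M')^{W_I}\subset(M')^{s_\alpha}$, the operator $D_\alpha$ is the one obtained from the set $\{\alpha\}$, so it does not depend on $I$. Now apply (a).

(2) By (1), the ring $\bH$ acts on $M[1/\ell]$. Since $M$ is projective, neither $M$ nor $M/(1-t_\alpha^{-1})M$ has $\ell$-torsion, and $1-t_\alpha^{-1}$ is injective on $M$. So $D_\alpha$ preserves $M\subset M[1/\ell]$.
\end{proof}

\section{A Mellin transform for reductive groups}

\subsection{Intertwining functors}
Let $A$ be a coefficient ring and let $\cL$ be a tame rank one $A$-local system on $T$. We again write $t_\alpha\in A^\times$ for its monodromy along $\check\alpha$, and we write $\cL|_B$ for its pull-back to $B$. A complex $M$ on a $G$-variety $Y$ is called \emph{$(B,\cL)$-equivariant} if its pull-back along $B\times Y\to Y$ is isomorphic to $\cL|_B\boxtimes M$. We impose no cocycle condition.

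For a second Borel subgroup $B'=TU'$ put
\[
I^*_{B'B}=\Av_*^{U'\cap U^-},\qquad I^!_{B'B}=\Av_!^{U'\cap U^-}.
\]
On $U$-equivariant complexes these are shifts of $\Av_*^{U'}$ and $\Av_!^{U'}$. They take $(B,\cL)$-equivariant complexes to $(B',\cL)$-equivariant ones. They factor along any minimal gallery from $B$ to $B'$, and $I^!_{B'B}$ is left adjoint to $I^*_{BB'}$. The following properties are well known for monodromic sheaves on $G/U$; see for example \cite{LY,Et}.

\begin{lemma}\label{intertwining}
Let $M$ be $(B,\cL)$-equivariant.
\begin{enumerate}
\item For $G$-equivariant morphisms $f$, the natural maps $I^!_{B'B}f_*M\to f_*I^!_{B'B}M$ and $I^!_{B'B}f^!M\to f^!I^!_{B'B}M$ are isomorphisms.
\item If $t_\alpha-1\notin\fp$ for all roots $\alpha$ of $U'\cap U^-$, then $I^!_{B'B}M\to I^*_{B'B}M$ is an isomorphism at $\fp$.
\item The adjunction maps $M\to I^*_{BB'}I^!_{B'B}M$ and $I^!_{BB'}I^*_{B'B}M\to M$ are isomorphisms.
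\end{enumerate}
\end{lemma}

\begin{proof}
Let $V=U'\cap U^-$. The action map $V\times Y\to Y$ is the composite of the embedding $(v,y)\mapsto(vB,vy)$ into $G/B\times Y$ and the proper projection to $Y$. Let $\sigma$ be a section of $G\to G/B$ over an open set $\Omega$. Change coordinates on $\Omega\times Y$ by $(\omega,y)\mapsto(\omega,\sigma(\omega)y)$. Then $A_V\boxtimes M$ becomes $\cE\boxtimes M$, where $\cE$ is the pull-back of $\cL|_B$ along $v\mapsto v^{-1}\sigma(vB)$. Its two extensions to $\Omega\times Y$ are $j_!\cE\boxtimes M$ and $j_*\cE\boxtimes M$, where $j$ is the inclusion of the cell $VB/B$. Part (1) now follows from the K\"unneth formula.

For (2) and (3) we may assume that $B$ and $B'$ are adjacent, separated by a root $\alpha$. The closure of the cell is then $\mathbb P^1$, and $\cE$ has monodromy $t_\alpha^{\pm1}$ at the missing point. So the cone of $j_!\cE\to j_*\cE$ is killed by $t_\alpha-1$. This proves (2).

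The complex $M$ is a direct summand of $\cL|_B*M\simeq R\Gamma(B,A)\otimes M$. The action map $G\times Y\to Y$ is equivariant for left translation on $G$. So by (1) and the K\"unneth formula it is enough to prove (3) for $Y=G$ and $M=\cL|_B$. By Nakayama's lemma we may take $A$ to be a field. The complex $I^*_{BB'}I^!_{B'B}M$ is supported on $B$, because its costalks on the other cell are the cohomology of $\bA^1$ with coefficients in the extension by zero of a Kummer sheaf. It is thus a tensor product of $M$ with a complex of vector spaces. The functor $I^!_{B'B}$ induces an isomorphism on $\mathrm{Ext}^*(M,M)=H^*(B)$, so the first adjunction map is an isomorphism. The second follows by duality.
\end{proof}

\subsection{The functor $J_\chi$}
Let $Z$ be a variety with an action of $G\times G$. For $H\subset G$ write $H_1=H\times1$ and $H_2=1\times H$, and write $\Delta H$ for the diagonal copy. Unless stated otherwise, convolutions and $\Pi_\chi$ refer to the action of $G_1$. For $K\in D(Z/\Delta G,\La)$ define
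\[
\Theta_\chi K=\Pi_\chi\Av_*^{U_1}K,\qquad J_\chi K=\Av_!^{U_2^-}\Theta_\chi K\in D(Z,R).
\]
The complex $\Theta_\chi K$ is $(B_1,\hL_\chi)$-equivariant. Since $K$ is $\Delta B$-equivariant, it is also $(B_2,\hL_\chi^{-1})$-equivariant. Thus $J_\chi K=I^!_{B^-B}\Theta_\chi K$ for the action of $G_2$, and Lemma \ref{intertwining} applies.

\begin{thm}\label{J}
Let $\La\in\{\kappa,\cO,E\}$.
\begin{enumerate}
\item The functor $J_\chi$ is t-exact.
\item If $J_\chi K=0$ for all $\chi$, then $K=0$.
\end{enumerate}
\end{thm}

As in Proposition \ref{torus}, the cases $\cO$ and $E$ follow from the case $\kappa$. For the rest of this section $\La=\kappa$, so that $\dim R=r$. We drop $\chi$ from the notation. In the next four lemmas $K$ is perverse.

\begin{lemma}\label{right exact}
We have $JK\in\pD^{\leq0}$.
\end{lemma}

\begin{proof}
Let $\widetilde Z=(G\times G)\times^{\Delta G}Z$, with inclusion $\iota:Z\to\widetilde Z$ and action map $f:\widetilde Z\to Z$. By Lemma \ref{intertwining}(1) we have $JK=f_*J(\iota_*K)$. The preimage of the big cell under $\widetilde Z\to(G\times G)/\Delta G=G$ is $U_2^-\times B_1\times Z$. The complex $J(\iota_*K)$ is the extension by zero of $\La[d]\boxtimes\hL|_B[d+r]\boxtimes K$ from this open set. The open embedding is affine, so $J(\iota_*K)$ is perverse. The map $f$ is affine too, and the lemma follows.
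\end{proof}

\subsection{The closed point}

\begin{lemma}\label{closed point}
We have $JK\otimes^L_R\kappa\in\pD^{\geq-r}$.
\end{lemma}

\begin{proof}
Write $\bar\Theta$ and $\bar J$ for the reductions modulo $\fm$, in which $\hL_\chi$ is replaced by $\cL_\chi$. For $B'=B$ or $B^-$, let $\cC(B')$ be the twisted equivariant derived category of $Z$, in the usual sense, for the group $B\times B'$ and the local system $\cL_\chi\boxtimes\cL_\chi^{-1}$. By Lemma \ref{intertwining}(3), the functor $I^*=\Av_*^{U_2}:\cC(B^-)\to\cC(B)$ is an equivalence with inverse $\Av_!^{U_2^-}$.

The twist is trivial on $\Delta B$, so there is a forgetful functor $\cC(B)\to D(Z/\Delta B,\kappa)$. Its right adjoint sends $K$ to $\cL_\chi|_B*K=\bar\Theta K[-d-r]$. In particular $\bar JK$ is an object of $\cC(B^-)$.

Consider the maps $Z/\Delta T\xrightarrow{\ \rho\ }Z/\Delta B\xrightarrow{\ \tau\ }Z/\Delta G$. Let $N\in\cC(B^-)$ be perverse. Since $\Delta B/\Delta T=(B\times B)/(B\times T)$, base change identifies the image of $I^*N$ in $D(Z/\Delta B,\kappa)$ with $\rho_*N[d]$. Since $\tau$ is smooth and proper, $\tau_*[2d]$ is left adjoint to $\tau^*$. Hence
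\begin{align*}
\Hom(N,\bar JK[i])&=\Hom(I^*N,\bar\Theta K[i])\\
&=\Hom(\rho_*N[d],\tau^*K[i+d+r])\\
&=\Hom((\tau\rho)_*N[2d],K[i+r]).
\end{align*}
The map $\tau\rho$ is affine, with fiber $G/T$ of dimension $2d$. So $(\tau\rho)_*N[2d]\in\pD^{\leq0}$, and the last group is zero for $i<-r$.
\end{proof}

\subsection{The other primes}
For a prime $\fp\subset R$, let $\Sigma_\fp$ be the set of roots $\alpha$ with $t_\alpha-1\in\fp$, where $t_\alpha$ is the monodromy of $\hL_\chi$.

\begin{lemma}\label{Levi}
Let $P=LV\supset B$ be a parabolic subgroup such that the elements of $\Sigma_\fp$ are roots of $L$. Assume Theorem \ref{J}(1) for $L$. Then $JK\in\pD^{\geq0}$ at $\fp$.
\end{lemma}

\begin{proof}
Let $V^-$ be the opposite unipotent radical. Put $B_L=B\cap L=TU_L$ and $B'=B_LV^-$. Write $\Theta^L$ and $J^L$ for the functors attached to $L$. The complex $K^-=\Av_!^{V_2^-}K$ is $\Delta L$-equivariant and lies in $\pD^{\geq0}$. There are natural maps
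\[
\Av_!^{V_2^-}\Theta K\longrightarrow\Theta K^-\longrightarrow\Theta\Av_*^{V_2^-}K=\Av_*^{V_2^-}\Theta K.
\]
Their composite is the map $I^!_{B'B}\Theta K\to I^*_{B'B}\Theta K$ for $G_2$. By Lemma \ref{intertwining}(2) it is an isomorphism at $\fp$. Apply $\Av_!^{U_{L,2}^-}$. We find that, at $\fp$, each $\pH^iJK$ embeds in the $i$-th perverse cohomology of
\[
\Av_!^{U_{L,2}^-}\Theta K^-=\Av_!^{U_{L,2}^-}\Av_*^{V_1}\Theta^LK^-\simeq\Av_*^{V_1}J^LK^-.
\]
The last isomorphism is Lemma \ref{intertwining}(1) for the group $L_2$.

By assumption $J^LK^-\in\pD^{\geq0}$. The complex $K^-$ is equivariant for $V_2^-$ and for $\Delta V^-$, hence for $V_1^-$. So $J^LK^-$ is $(B'_1,\hL)$-equivariant, and $\Av_*^{V_1}$ acts on it as $I^*_{BB'}$. By Lemma \ref{intertwining}(2), at $\fp$ we may replace this functor by $\Av_!^{V_1}$, which is left t-exact.
\end{proof}

We now vary the Borel subgroup containing $T$, and record it as a subscript.

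\begin{lemma}\label{change}
Suppose that no root in $\Sigma_\fp$ separates $B$ from $B'$. If $J_{B'}K\in\pD^{\geq0}$ at $\fp$, then $J_BK\in\pD^{\geq0}$ at $\fp$.
\end{lemma}

\begin{proof}
A further subscript $1$ or $2$ indicates the factor through which an intertwining functor acts. By $\Delta U'$-equivariance we have $\Av_*^{U'_2}K\simeq\Av_*^{U'_1}K$. Applying $\Pi\Av_*^{U_1}$ and cancelling a common shift gives
\[
I^*_{B'B,2}\,\Theta_BK\simeq I^*_{BB',1}\,\Theta_{B'}K.
\]
By Lemma \ref{intertwining}(3) we have $\Theta_BK\simeq I^*_{BB^-,2}J_BK$, and likewise for $B'$. Moreover
\[
I^*_{B'B}I^*_{BB^-}=I^*_{B'B}I^*_{BB'^-}I^*_{B'^-B^-}=I^*_{B'B'^-}I^*_{B'^-B^-}.
\]
Substitute these, and use Lemma \ref{intertwining}(3) twice more. We obtain
\[
J_BK\simeq I^!_{B^-B'^-,2}\,I^*_{BB',1}\,J_{B'}K.
\]
At $\fp$ we may replace $I^*_{BB',1}$ by $I^!_{BB',1}$. Both $!$-functors are left t-exact.
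\end{proof}

\subsection{Proof of Theorem \ref{J}}
(1) We use induction on the semisimple rank. For tori the statement is Proposition \ref{torus}. Write $T=T_{\rm der}\times T'$, where $T_{\rm der}$ is a maximal torus of the derived group. Lemma \ref{intertwining}(1) gives $J^G=\Pi^{T'}J^{G_{\rm der}}$, and $\Pi^{T'}$ is t-exact by Proposition \ref{torus}(1). So we may assume that $G$ is semisimple.

Let $K$ be perverse and let $\fp\neq\fm$. The coroots of $\Sigma_\fp$ do not span $X\otimes\bQ$, since otherwise $R/\fp$ would be finite. Hence $\Sigma_\fp$ consists of roots of a proper Levi subgroup $L\supset T$. Choose a parabolic subgroup $LV'$ and put $B'=(B\cap L)V'$. Lemma \ref{Levi} applies to $B'$, and no root of $L$ separates $B$ from $B'$. By Lemma \ref{change}, $JK\in\pD^{\geq0}$ at $\fp$.

It follows that each $\pH^iJK$ with $i<0$ is killed by a power of $\fm$. If one of them were non-zero, Lemma \ref{algebra}(3) would contradict Lemma \ref{closed point}. Together with Lemma \ref{right exact}, this shows that $JK$ is perverse.

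(2) Suppose that $J_\chi K=0$ for all $\chi$. By Lemma \ref{intertwining}(3) and Proposition \ref{torus}(2) we have $\Av_*^{U_1}K=0$. The complex $\Spr*K$ is the direct image of a complex on $G/B\times Z$, namely the family of averages of $K$ over the conjugates of $U$. The pull-back of this family along $(g,z)\mapsto(gB,(g,g)z)$ is a shift of $\kappa_G\boxtimes\Av_*^{U_1}K$. So $\Spr*K=0$.

Let $Q$ be the kernel of the surjection $\epsilon:\Spr\to\delta_e$. Then $K\simeq Q*K[1]$. As $G$ is affine, $Q*(-)$ is right t-exact. So $K\in\pD^{\leq n}$ implies $K\in\pD^{\leq n-1}$, and $K=0$. \qed

\section{Proof of Theorem \ref{integral}}

Until the last paragraph of this section, $\La$ is $\kappa$ or $\cO$. Fix $\chi$ and put $\theta=W\chi$. Let $G\times G$ act on $G$ by $(a,b)g=agb^{-1}$, and on $G\times T$ through the first factor.

\subsection{The kernel of $J_\chi\circ\Ind$}
Put
\[
\cK=J_\chi\cS,\qquad\cK^0=\Av_!^{U_2^-}\Pi_\chi\cS^0,\qquad J^0_\chi\cF=\Av_!^{U_2^-}\Pi_\chi\cF_B.
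\]
The complex $\cK$ is perverse by Theorem \ref{J}. The complex $\cK^0$ is perverse, and so is $J^0_\chi\cF$ for perverse $\cF$, because both are extensions by zero of shifted local systems from the big cell. The map $u$ of \eqref{u} induces $v:\cK^0\to\cK$. By base change and Lemma \ref{intertwining}(1), the map $\langle v,\cF\rangle$ is identified with
\[
v_\cF=\Av_!^{U_2^-}\Pi_\chi(u_\cF):J^0_\chi\cF\longrightarrow J_\chi\Ind(\cF).
\]
The identification of the targets is natural in $\cS$ and $\cF$, and is compatible with automorphisms of the parameter space $T$. It therefore respects the actions of $W$.

Call a complex of $\La$-sheaves on $G\times T$ \emph{monodromic} if it lies in the triangulated category generated by the objects $P\boxtimes\cL_{\chi'}^{-1}$ with $P\in D(G,\kappa)$ and $\chi'\in\theta$. If $P$ is simple perverse, then so is $P\boxtimes\cL_{\chi'}^{-1}[r]$. Hence this class is stable under perverse cohomology and perverse subquotients.

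\begin{lemma}\label{Mackey}
The complexes $\cK\otimes^L_RR/\fm^n$ and $\cK^0\otimes^L_RR/\fm^n$ are monodromic.
\end{lemma}

\begin{proof}
We may take $n=1$. The claim for $\cK^0$ is clear, since the reduction of $\Pi_\chi\cS^0$ is a shift of $\cL_\chi|_B\boxtimes\cL_\chi^{-1}$. For $\cK$ it suffices to treat $\cL_\chi|_B*\cS$. Up to shift, this is the direct image of $\cL_\chi|_B\boxtimes\kappa$ under
\[
B\times\widetilde G\to G\times T,\qquad(b,g,xB)\mapsto(bg,\tilde q(g,xB)).
\]
Stratify the source according to the Bruhat cell of $xB$. The strata are smooth, so our complex is an iterated extension of shifts of direct images from the strata.

On the stratum of $w$, choose $x$ in $(U\cap wU^-w^{-1})\dot w$, so that $xTx^{-1}\subset B$. Let $t\in T$ act by
\[
(b,g,xB)\mapsto(bxt^{-1}x^{-1},\ xtx^{-1}g,\ xB).
\]
This action covers translation by $t$ on the second factor of $G\times T$. The local system is equivariant against $w^*\cL_\chi^{-1}$. So its direct image has the form $P\boxtimes w^*\cL_\chi^{-1}$.
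\end{proof}

\begin{lemma}\label{pairing}
Let $\cQ$ be a monodromic perverse sheaf and let $\cF$ be perverse. Then the perverse sheaf $P=\cQ|_{G\times1}[-r]$ carries an action of $R_\theta$. We have $\langle\cQ,\cF\rangle\in\pD^{\leq0}$ and
\[
\pH^0\langle\cQ,\cF\rangle\simeq P\otimes_{R_\theta}\fM_\theta(\cF).
\]
The action and the isomorphism are natural in $\cQ$ and $\cF$, and are compatible with the action of $W$ on $T$.
\end{lemma}

\begin{proof}
For a local system $\cE$ of free $\La$-modules on $T$ and a perverse sheaf $P'$ on $G$, we have
\begin{equation}\label{Kunneth}
\langle P'\boxtimes\cE[r],\cF\rangle=P'\otimes^L_\La R\Gamma(T,\cE\otimes\cF)\in\pD^{\leq0}.
\end{equation}
So $\langle-,\cF\rangle$ is right t-exact on monodromic complexes.

For a suitable $N$ prime to $p$, the pull-back of $\cQ$ along the $N$-th power map of $T$ is $P\boxtimes\La[r]$ (cf. \cite{Ve}). This follows by induction on the length. Indeed, such pull-backs trivialize the $\cL_{\chi'}$, and they kill the part of an extension class that comes from $H^1(T)$, since that part is torsion.

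The descent datum is an action of $\Gamma=T[N]=\pi/N\pi$ on $P$. We normalize it so that $\cL_{\chi'}^{-1}$ corresponds to $\chi'$. It factors through the direct factor $\La[\Gamma]_\theta$ of $\La[\Gamma]$, which is a quotient of $R_\theta$. Put $\cE=\hL_\theta^{-1}\otimes_{R_\theta}\La[\Gamma]_\theta$. By \'etale descent, $\cQ$ is the sheaf of coinvariants $(P\boxtimes\cE[r])_\Gamma$, where $\gamma$ acts as $\gamma\boxtimes\gamma^{-1}$. Now use right exactness, \eqref{Kunneth}, and the equality $H^0(T,\cE\otimes\cF)=\fM_\theta(\cF)\otimes_{R_\theta}\La[\Gamma]_\theta$. The construction is canonical and is unchanged when $N$ is replaced by a multiple. This gives the compatibilities.
\end{proof}

\subsection{Reduction to the Springer sheaf}
By Lemma \ref{Mackey}, the perverse sheaves $\cK/\fm^n\cK$ and $\cK^0/\fm^n\cK^0$ are monodromic. Let $P_n$ and $P_n^0$ be the sheaves attached to them by Lemma \ref{pairing}. They form inverse systems, and $W$ acts $R_\theta$-semilinearly on $P_n$. For a finite $R_\theta\rtimes W$-module $M$, define the pro-objects
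\[
\cP^0(M)=(P^0_n\otimes_{R_\theta}M)_n,\qquad\cP(M)=(P_n\otimes_{R_\theta}M)_n.
\]
The group $W$ acts diagonally on $\cP(M)$, and $v$ gives a natural map $\cP^0(M)\to\cP(M)$. Composing it with the two evident surjections, we get natural maps
\[
a_M:\cP^0(M)\to\cP(M)_W,\qquad b_M:\cP^0(M)\to\Nm\cP(M).
\]
All these functors are additive in $M$. The source and target of $a_M$ are right exact in $M$.

Let $\cF$ be any $W$-equivariant perverse sheaf. By Lemmas \ref{Mackey} and \ref{pairing},
\[
J_\chi\Ind(\cF)/\fm^n=\pH^0\langle\cK\otimes^L_RR/\fm^n,\cF\rangle=\pH^0\langle\cK/\fm^n\cK,\cF\rangle=P_n\otimes_{R_\theta}\fM_\theta(\cF).
\]
The same computation applies to $J^0_\chi\cF$. Let $\Phi$ be the quotient $\Ind(\cF)_W$ (resp. $\Nm\Ind(\cF)$) of $\Ind(\cF)$. Let $\bar u_\cF:\cF_B\to\Av_*^U\Phi$ be the map induced by $u_\cF$. By Theorem \ref{J}(1) and Lemma \ref{algebra}(2), we obtain the following criterion:
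\begin{equation}\label{criterion}
\text{$J^0_\chi\cF\to J_\chi\Phi$ is an isomorphism}\iff\text{$a_M$ (resp. $b_M$) is one for $M=\fM_\theta(\cF)$}.
\end{equation}

Take $\cF=\delta_z\otimes\sgn$ with $z$ central. Then $\Ind(\cF)$ is the translate of $\Spr$ by $z$. By Lemma \ref{Springer} and the sentence preceding it, $\bar u_\cF$ is an isomorphism; in the case of coinvariants this uses that $2$ is invertible. By \eqref{criterion} and Lemma \ref{presentation}(2), the map $a_M$ (resp. $b_M$) is an isomorphism for $M=R'_\theta\otimes\sgn$.

By right exactness, $a_M$ is then an isomorphism for $M=(R'_\theta\otimes_{S'_\theta}N)\otimes\sgn$ with $N$ finite. By additivity, $b_M$ is an isomorphism for such $M$ when $N$ is projective. Both statements pass to direct summands.

Now let $\cF$ be as in Theorem \ref{integral}. By Lemma \ref{presentation}(1) and \eqref{criterion}, the map $\Av_!^{U_2^-}\Pi_\chi(\bar u_\cF)$ is an isomorphism for every $\chi$. By Lemma \ref{intertwining}(3), so is $\Pi_\chi(\bar u_\cF)$. By Proposition \ref{torus}(2), $\bar u_\cF$ is an isomorphism. This proves the theorem for $\kappa$ and $\cO$.

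For $\La=E$, choose a $W$-equivariant perverse $\cO$-form of $\cF$. All the functors above are $\cO$-linear. The functor of Lemma \ref{algebra}(2) is exact and faithful, so it remains exact and conservative when $\ell$ is inverted. The argument therefore applies unchanged in the categories obtained by inverting $\ell$. \qed

\section{Proof of Theorem \ref{main}}

Part (1) follows from Proposition \ref{central implies descent}(1), Theorem \ref{integral}(1) and Verdier duality. It remains to give the two counterexamples.

\subsection{Characteristic $2$}
Let $G=\mathrm{SL}_2$ and let $\La$ have characteristic $2$. The sheaf $\delta_1$ is central, because the sign character is trivial. The sheaf $\Ind(\delta_1)$ is supported on the unipotent variety. It has rank one on the regular unipotent class, so $W$ acts trivially there. For $x\notin B$ the trace maps $xU$ isomorphically onto $\bA^1$. Thus $xU$ contains exactly one unipotent element, and this element is regular. Hence $H^*_c(xU,\Ind(\delta_1)^W)\neq0$.

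\subsection{Characteristic $3$}
Let $G=\mathrm{GL}_3$, let $\La=\kappa$ have characteristic $3$, and let $p\neq2$. Take $\theta=\{1\}$, so that $R=\kappa[[y_1,y_2,y_3]]$ with $W=S_3$ permuting the variables. The coinvariant algebra $C=R\otimes_{R^W}\kappa$ is graded and Gorenstein, and its top piece $C_3$ is the sign representation.

Since $H^1(S_3,\sgn)\neq0$, there is a cocycle $c:W\to C_3$ that is not a coboundary. Let $M=C\oplus C$, with the semilinear action
\[
w(a,b)=(wa+c(w)\,wb,\ wb).
\]
We get an extension $0\to C\to M\to C\to0$ of $R\rtimes W$-modules. The map $M^W\to C^W$ is not surjective. Indeed, if $(a,1)$ were invariant, then $c$ would be the coboundary of the degree three part of $-a$.

For an $R\rtimes W$-module $N$ of finite length, let $\cF_N$ be the $W$-equivariant local system on $T$ with fiber $N\otimes\sgn$ at $1$, shifted by $[3]$. The Verdier dual $\bD\cF_C$ has fiber $C$. Since $W$ acts on $H^3(T)$ by the sign character, $\fM_1(\bD\cF_C\otimes\sgn)=C$. The other $\fM_\chi$ vanish. So $\bD\cF_C$ satisfies descent, and $\Ind(\cF_C)^W$ is vanishing by Theorem \ref{integral}(1).

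The group $W$ acts trivially on $\Tor^R_*(C,\kappa)=\Tor_*^{R^W}(\kappa,\kappa)$, so $\cF_C$ is central. As $2$ is invertible, the extension $\cF_M$ is central too. We show that $\Ind(\cF_M)^W$ is not vanishing.

Let $q:T\to T/\!/W$ be the quotient map, and put $\Psi_N=(q_*\cF_N)^W$, with invariants taken in perverse sheaves. On the set of regular matrices, $\Ind(\cF_N)^W$ is a shift of the pull-back of $\Psi_N$ along the characteristic polynomial map, which is smooth there. Define $Q$ by the exact sequence
\begin{equation}\label{four term}
0\to\Psi_C\to\Psi_M\to\Psi_C\to Q\to0.
\end{equation}
A non-scalar point of $T$ has a stabilizer of order at most $2$. So $Q$ is supported on the image of the scalars.

To see that $Q\neq0$, consider the invariant function $f=\sum(t_i-1)^2$. Its only critical point is the non-degenerate one at $1$, and $W$ acts on its vanishing cycle by the sign character. So the vanishing cycles of $q_*\cF_N$ along $f$ form the skyscraper at $q(1)$ with stalk $N$. The vanishing cycle functor is exact on perverse sheaves. Hence it sends $Q$ to the cokernel of $M^W\to C^W$, which is non-zero.

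Choose a scalar $z$ such that the stalk of $Q$ at $q(z)$ is non-zero. Let $x$ be $z$ times a cyclic permutation matrix, so that
\[
xU=\left\{z\begin{pmatrix}0&0&1\\1&u_1&u_2\\0&1&u_3\end{pmatrix}\right\}.
\]
These matrices are regular. The coefficients of their characteristic polynomials are, up to sign, $z(u_1+u_3)$, $z^2(u_1u_3-u_2)$ and $z^3$. So $xU$ is a trivial $\bA^1$-bundle over the plane $H=\{\det=z^3\}\subset T/\!/W$. Thus $R\Gamma_c(xU,\Ind(\cF_N)^W)$ is a shift of $R\Gamma_c(H,\Psi_N)$. This is zero for $N=C$. The complex $Q|_H$ is non-zero and has finite support. By \eqref{four term}, $R\Gamma_c(H,\Psi_M)\neq0$. \qed

\section{Proof of the exactness conjecture}

\subsection{Proof of Theorem \ref{amplitude}}
Let $Z=Y\times G$, with the action $(a,b)(y,g)=(ay,bg)$. Let $K$ be the perverse pull-back of $M$ along the smooth surjection $(y,g)\mapsto g^{-1}y$. It is $\Delta G$-equivariant. Since $\Phi$ is conjugation equivariant, $\Phi*K$ is the perverse pull-back of $\Phi*M$. So it suffices to bound the degrees of $\Phi*K$.

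Put $\cF=\Res\Phi$. We have
\[
\hL_\chi[r]*\La_U[d]*\Phi\simeq\hL_\chi[r]*\cF_B\simeq\fM_\chi(\cF)\otimes_R\hL_\chi|_B[d+r].
\]
By associativity of convolution,
\[
J_\chi(\Phi*K)\simeq\fM_\chi(\cF)\otimes^L_RJ_\chi K.
\]
By hypothesis, $\fM_\chi(\cF)$ is represented by a complex of finite projective $R$-modules in degrees $[m,m']$. By Theorem \ref{J}(1), $J_\chi K$ is perverse, and $J_\chi\pH^i(\Phi*K)=\pH^iJ_\chi(\Phi*K)=0$ for $i\notin[m,m']$. This holds for every $\chi$. By Theorem \ref{J}(2), $\pH^i(\Phi*K)=0$ for these $i$. \qed

\subsection{Proof of Corollary \ref{Bessel}}
Let $\cF=\mathrm{pr}_*\mathrm{tr}^*\cL_\psi[n]$, with coefficients in $\cO$. For every tame character $\xi$,
\[
R\Gamma(T,\cF\otimes^L\cL_\xi)=\bigotimes_{i=1}^nR\Gamma(\Gm,\cL_\psi\otimes\lambda_i^*\cL_\xi)[1].
\]
By the Grothendieck--Ogg--Shafarevich formula, this is one-dimensional and lies in degree zero. So each $\fM_\chi(\cF)$ is free of rank one. By Proposition \ref{torus}, $\cF$ is perverse and torsion-free, and it is flat.

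The isomorphisms that define its $W$-equivariant structure exist over $\cO$. The identities between them can be checked over $E$, because $\cF$ is torsion-free. As recalled in Section \ref{BK}, $\cF\otimes E$ is $*$-central. So $\cF$ satisfies descent, by Proposition \ref{central implies descent}(2).

Put $\Phi=\Nm\Ind(\cF)$. It is torsion-free, being a subobject of $\Ind(\cF)$, and $\Phi\otimes E=\Phi^*_{G,\rho}$. By Theorem \ref{integral}(2), it is $*$-vanishing with $\Res\Phi\simeq\cF$. The same then holds for $\Phi\otimes E$ and $\Phi\otimes^L\kappa$. Theorem \ref{amplitude}, with $m=m'=0$, shows that convolution with each of the three sheaves is t-exact.

For $\Phi_{G,\rho}$, take the Verdier dual of the sheaf $\Phi$ attached to $\psi^{-1}$. Its reduction to $\kappa$ is perverse, so it is perverse and torsion-free. Duality shows that it is vanishing, and that $!$-convolution with it is t-exact over $\kappa$ and $E$. Exactness over $\cO$ follows from Lemma \ref{algebra}(1). \qed

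\end{document}
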